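# Complexity Classification of the Six-Vertex Model on the Square Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complexity of the six-vertex model with translation-invariant weights on a square grid, where the only input is the boundary condition. The partition function is computable in polynomial time if some weight is zero or the weights satisfy the free-fermion equation, and it is #P-hard for all other algebraic complex weights. On rectangles, hardness persists with domain wall conditions on three sides. In particular, counting monotone triangles with a given bottom row is #P-hard.

## 1. Introduction

Complexity theory and statistical mechanics study the same partition functions on very different inputs. A hardness proof usually builds a graph that encodes a computation. In physics the graph is a piece of a lattice, every site has the same weights, and only the boundary condition varies. Hardness in the first setting leaves the second open.

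The six-vertex model is a natural place to examine this gap, because on the square lattice it is the standard example of an exactly solvable model. Lieb [13] found the entropy of square ice by the Bethe ansatz. With domain wall boundary conditions, the partition function of a finite square is a determinant [11]. Kuperberg [12] used this determinant to count alternating sign matrices. One could hope that the same methods give an efficient algorithm for every boundary condition.

In this paper we determine exactly when such an algorithm exists, assuming $\mathrm{FP}\ne\#\mathrm P$. Write the six weights as $a_1,a_2,b_1,b_2,c_1,c_2$. The problem is in polynomial time if
$$a_1a_2b_1b_2c_1c_2\,(a_1a_2+b_1b_2-c_1c_2)=0,$$
and is #P-hard otherwise. Hardness already holds when three sides of a rectangle keep their domain wall values. Since four such sides give a determinant, the number of free sides cannot be reduced.

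Several dichotomies are known when the graph is part of the input. Cai, Fu and Xia [4] classified the six-vertex model on 4-regular graphs, and Cai, Fu and Shao [3] classified it on planar graphs. Later results cover the planar eight-vertex model [5], weighted Eulerian orientations of arbitrary degree [15, 8], and all complex Boolean Holant problems [14]. Their reductions choose the graph and the order of the edges at each vertex. Neither choice is available here.

The closest of these results is [3]. For nonzero weights, its only tractable case is the free-fermion case. We show that every other setting of nonzero weights is hard on the square grid itself. A finite grid needs a boundary condition, whereas the graphs in [3, 4] have no dangling edges, so the theorems do not formally contain one another.

A grid has no room for gadgets, and our proof uses none. The partition function is a polynomial in the positions of the boundary arrows. Oracle access to actual grids lets us evaluate this polynomial at positions that are out of order, or are not integers. We then send interleaved groups of positions to infinity. Each group leaves behind an adjustable linear combination of positions for one remaining arrow. These linear combinations are enough to encode a permanent.

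## 2. Preliminaries and notations

Consider a rectangle of vertices of $\mathbb Z^2$ with $h$ rows and $\ell$ columns. Every vertex has four edges, and edges leaving the rectangle are *boundary edges*. An edge is *occupied* if its arrow points up or to the right, and *empty* otherwise. The valid local configurations have the following weights.

| occupied edges | none | all four | bottom, top | left, right | left, top | bottom, right |
|---|---|---|---|---|---|---|
| weight | $a_1$ | $a_2$ | $b_1$ | $b_2$ | $c_1$ | $c_2$ |

The three pairs of weights are the three complementary pairs of [4]. Occupied edges form paths going up and to the right.

The weights are fixed algebraic numbers. The input lists the states of all boundary edges. The output $Z$ is the sum, over the valid configurations extending the input, of the product of the vertex weights. Reductions are polynomial-time Turing reductions.

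A boundary condition is a *three-sided domain wall* if all top edges are occupied and all bottom and right edges are empty. If all left edges are also occupied, it is the usual domain wall condition.

We reduce from the following problem.

**Theorem 2.1** (Valiant [17]). *Counting the perfect matchings of a bipartite graph is #P-hard.*

The *reduced model* with parameters $(\alpha,\gamma)$ has $a_2=\alpha$, $c_2=\gamma$, and all other weights equal to 1.

**Lemma 2.2.** *Suppose $a_1b_1b_2c_1\neq0$. Up to a nonzero factor computable from the boundary, $Z$ is the partition function of the reduced model with*
$$\alpha=\frac{a_1a_2}{b_1b_2},\qquad \gamma=\frac{c_1c_2}{b_1b_2}.$$

*Proof.* Let $u,u',v$ count the vertices whose bottom, top and right edge, respectively, is occupied. The boundary determines the number of paths crossing each horizontal or vertical cut, so it determines $u,u',v$.

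Suppose there are $p$ vertices of type $a_2$ and $q$ of type $c_2$. Then the types $b_1,b_2,c_1,a_1$ occur
$$u-p-q,\qquad v-p-q,\qquad u'-u+q,\qquad h\ell-u'-v+p$$
times. The weight of the configuration is therefore $a_1^{h\ell-u'-v}b_1^ub_2^vc_1^{u'-u}\alpha^p\gamma^q$. ∎

For the reduced model, let $K=\mathbb Q(\alpha,\gamma)$ and put
$$\kappa=1+\alpha-\gamma,\qquad g(z)=1-\kappa z,\qquad s(z,w)=g(z)+\alpha zw,$$
$$\mu(z)=\frac1{1-z},\qquad \lambda(z)=1+\frac{\gamma z}{1-z}.$$
The free-fermion equation becomes $\kappa=0$. All series below are formal power series.

For $F\in K[[z_1,\dots,z_n]]$, define
$$\operatorname{Asym}F=\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)F(z_{\sigma(1)},\dots,z_{\sigma(n)}),\qquad [F]=\operatorname{Asym}\Big(F\prod_{i<j}s(z_i,z_j)\Big).$$
We multiply these expressions by the rule
$$[F][G]=[F(z_1,\dots,z_n)\,G(z_{n+1},\dots,z_{n+m})].$$
This is well defined, because the product of the factors $s$ between the two groups of variables is symmetric in each group. It is a shuffle product in the sense of Feigin and Odesskii [6].

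A *state* is a formal linear combination of sets $x=\{x_1<\dots<x_n\}$ of occupied vertical edges on a horizontal cut. Columns are numbered from 0. We identify $x$ with
$$|x\rangle=[z_1^{x_1}\cdots z_n^{x_n}].$$
The lowest homogeneous part of $|x\rangle$ is $\operatorname{Asym}(z^x)$. Hence every antisymmetric series has a unique, possibly infinite, expansion in the $|x\rangle$. Let $\Lambda$ multiply a state by $\prod_i\lambda(z_i)$.

The next lemma is a form of the Bethe ansatz [13]; see also [2]. We include a proof valid for all parameters.

**Lemma 2.3.** *Consider one row with columns $0,1,2,\dots$ and finitely many occupied edges. It maps the state $v$ below it to $\Lambda v$ if its left boundary edge is empty, and to $[\mu]\Lambda v$ if that edge is occupied.*

*Proof.* Let $R$ be the action of a row that no path enters from the left. Let $R_m$ be the action when a path enters column $m$ from the left, defined on states with all positions at least $m$. We prove
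$$Rv=\Lambda v,\qquad R_mv=[z^m\mu]\Lambda v$$
by induction on the number of paths in $v$. Both identities are clear when there are none.

Write a basis state as $v=[z^j]v'$, where all positions in $v'$ exceed $j$. If no path enters from the left, the path in column $j$ goes straight or turns right. Thus
$$Rv=[z^j]Rv'+\gamma R_{j+1}v'=[z^j\lambda]\Lambda v'=\Lambda v.$$
An entering path either turns up before column $j$ or reaches that column. Thus
$$R_mv=\Big([z^m+\dots+z^{j-1}]\,[z^j\lambda]+\alpha[z^j][z^{j+1}\mu]\Big)\Lambda v'.$$
It remains to show that $\alpha[z^j][z^{j+1}\mu]=[z^j\mu][z^j\lambda]$. We have
$$\mu(z_1)\lambda(z_2)-\alpha z_2\mu(z_2)=\mu(z_1)\mu(z_2)\,s(z_2,z_1).$$
After multiplication by $(z_1z_2)^js(z_1,z_2)$ this is symmetric, so its antisymmetrization is zero. ∎

Let $L(F)$ be the coefficient of $z_1^0z_2^1\cdots z_n^{n-1}$ in $\operatorname{Asym}F$. An antisymmetric series has no terms of degree below $\binom n2$. Therefore
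$$L(FS)=S(0)\,L(F)\qquad\text{if $S$ is symmetric.}\tag{1}$$
This also holds when the coefficients are series in other variables.

For univariate series $P_1,\dots,P_n$, define
$$\mathcal A(P_1,\dots,P_n)=L\Big(\prod_iP_i(z_i)\prod_{i<j}s(z_i,z_j)\Big).$$
This is the coefficient of $|0,1,\dots,n-1\rangle$ in $[P_1]\cdots[P_n]$. It is multilinear, and it depends on each $P_i$ only modulo $z^n$. Finally, put
$$M(k_1,\dots,k_n)=\mathcal A(\lambda^{k_1},\dots,\lambda^{k_n}),\qquad \lambda^k=\sum_{j\ge0}\binom kj\Big(\frac{\gamma z}{1-z}\Big)^j.\tag{2}$$
Then $M$ is a polynomial of total degree at most $\binom n2$.

**Lemma 2.4.** *Take a three-sided domain wall with $n$ columns. Suppose its occupied left edges lie in rows $k_1<\dots<k_n$, numbered downward from 0. Then the reduced partition function is $M(k_1,\dots,k_n)$.*

*Proof.* Apply Lemma 2.3 from the bottom row upward. The final state is $[\mu\lambda^{k_1}]\cdots[\mu\lambda^{k_n}]$. Paths never move left, so the coefficient of $|0,\dots,n-1\rangle$ counts exactly the configurations in the rectangle. By (1), the symmetric factor $\prod_i\mu(z_i)$ can be omitted. ∎

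For $\alpha=\gamma=1$, this is a version of Fischer's operator formula for monotone triangles [7].

## 3. Main theorem

**Theorem 3.1.** *Fix algebraic complex weights $a_1,a_2,b_1,b_2,c_1,c_2$. Computing the six-vertex partition function of a square with a given boundary condition is #P-hard unless*

- *one of the six weights is zero, or*
- *$a_1a_2+b_1b_2=c_1c_2$.*

*In these two cases it is computable in polynomial time on all rectangles. In every other case it is also #P-hard on rectangles with a three-sided domain wall.*

We divide the proof according to the weights.

1. Some weight is zero. We obtain a product formula or a determinant.
2. All weights are nonzero and $\kappa=0$. We recall the free-fermion determinant.
3. All weights are nonzero and $\kappa\ne0$. We prove #P-hardness in three steps.
   - (a) An oracle for three-sided domain walls evaluates $M$ at every point of $K^n$.
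   - (b) Evaluations of $M$ give $\mathcal A$ on arbitrary series.
   - (c) Evaluations of $\mathcal A$ count perfect matchings.

When no weight is zero, Lemma 2.2 applies and $\kappa$ is defined. So these cases are exhaustive.

Taking all weights equal to 1 gives three combinatorial consequences.

**Corollary 3.2.** *It is #P-hard to count each of the following:*

1. *monotone triangles with a given bottom row, written in unary;*
2. *alternating sign matrices with given initial columns;*
3. *proper 3-colorings of a square grid with a given coloring of its boundary.*

*Proof.* We use the standard bijections [7, 12, 13]. With a three-sided domain wall, the occupied edges on successive vertical cuts form a monotone triangle with bottom row $k_1,\dots,k_n$.

Such a rectangle is also the last $n$ columns of an $h\times h$ domain wall square. Fix the first $h-n$ columns of the corresponding alternating sign matrix to be the unit vectors for the rows other than $k_1,\dots,k_n$. Its completions are then the configurations of the rectangle.

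Finally, ice configurations correspond to proper 3-colorings of the faces, up to a cyclic shift of the colors. Once one color is fixed, the boundary arrows and the boundary colors determine each other. ∎

## 4. Case 1: Some weight is zero

Determinant formulas for five-vertex models are known; see, for example, Motegi and Sakai [16]. We give an algorithm that allows arbitrary conditions on all four sides.

**Lemma 4.1.** *If one weight is zero, then $Z$ is computable in polynomial time on rectangles.*

*Proof.* Reversing all arrows exchanges the two weights in each pair. Reflecting the arrow picture from left to right exchanges $a_1$ with $b_2$ and $a_2$ with $b_1$. So we may assume $c_2=0$ or $a_2=0$.

In the other five weights, $Z$ is a polynomial of degree at most $h\ell$. By interpolation, it suffices to compute it when those weights lie in $\{1,\dots,h\ell+1\}$. By Lemma 2.2, we may then use the reduced model with $\gamma=0$ or $\alpha=0$. We also assume that the boundary has equally many entering and leaving paths, and that it prescribes a nonnegative number of paths on each cut. Otherwise $Z=0$.

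**Suppose $\gamma=0$.** The only turns are of type $c_1$. Along a row, a turn changes an occupied edge to an empty one, and up a column it does the reverse. If the two ends of some row or column require the opposite change, then $Z=0$.

Otherwise, call a row or column *active* if its ends differ. There are equally many active rows and columns, say $m$. Each contains exactly one turn, so configurations correspond to bijections between them.

The number of type $a_2$ vertices that lie in an inactive row or column is determined by the boundary. Call it $d$. The remaining type $a_2$ vertices correspond to pairs of active rows in which the higher row turns farther to the right. The generating function for inversions now gives
$$Z=\alpha^d\prod_{j=1}^m(1+\alpha+\dots+\alpha^{j-1}).$$

**Suppose $\alpha=0$.** Now $s(z,w)=g(z)$, so in exterior notation
$$|x\rangle=g^{n-1}z^{x_1}\wedge g^{n-2}z^{x_2}\wedge\dots\wedge z^{x_n}.$$
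Every factor has degree at most $x_n$. We use two linear maps on the factors.

- *Truncation at $m$* reduces modulo $z^m$. It fixes the states with $x_n<m$ and kills all others.
- *Removal at $m$* first truncates at $m+1$. It then sends $F+cz^m$, where $\deg F<m$, to $(F/g\bmod z^m)+ce$, where $e$ is a new basis vector.

Removal sends $|x',m\rangle$ to $|x'\rangle\wedge e$. It sends every other basis state to an expression without $e$. All later maps will fix $e$.

Start with the factors of the bottom boundary state, and process the rows upward. Suppose $n$ paths cross the cut below the current row. Following Lemma 2.3, multiply the series part of every factor by $\lambda$. If the left boundary edge is occupied, also prepend the factor $g^n\mu$.

If the right boundary edge is empty, truncate at $\ell$. If it is occupied, remove at $\ell$. This is correct because a leaving path may be regarded as turning up, with weight 1, in an extra column $\ell$.

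After the last row, process $m=\ell-1,\dots,0$. Remove at $m$ if the top edge of column $m$ is occupied, and truncate at $m$ otherwise.

Suppose the removals so far have introduced $e_1,\dots,e_j$. By induction, the part of the exterior product that contains all of them is $v\wedge e_j\wedge\dots\wedge e_1$, where $v$ is the true current state. At the end only the $e$-coordinates remain, and $Z$ is their determinant. Its entries come from polynomially many explicit linear maps of polynomial dimension. ∎

## 5. Case 2: Free-fermion weights

This case is classical.

**Lemma 5.1.** *If $\kappa=0$, the reduced partition function is computable in polynomial time on rectangles.*

*Proof.* Move a staircase cut from the left and bottom sides to the top and right sides, one vertex at a time. Order its $h+\ell$ edges from upper left to lower right. Each move replaces the adjacent edges (left, bottom) of a vertex by (top, right).

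If exactly one of these edges is occupied, the move acts by the matrix $\left[\begin{smallmatrix}1&1\\1&\gamma\end{smallmatrix}\right]$. If neither is occupied, the weight is 1. If both are occupied, the weight is $\alpha=\gamma-1$, which is the determinant of that matrix.

Thus each move acts by an exterior power of an $(h+\ell)\times(h+\ell)$ matrix. Consequently $Z$ is a minor of the product of these matrices, or is zero if the numbers of entering and leaving paths differ. ∎

## 6. Case 3: All other weights

Throughout this section $\alpha\gamma\kappa\ne0$. By Lemmas 2.2 and 2.4, an oracle for three-sided domain walls returns $M(k)$ for increasing nonnegative integers $k_i$ written in unary. We say that a quantity is *available* if it can be computed in polynomial time with this oracle.

Write $K=\mathbb Q(\theta)$ with $\theta$ an algebraic integer. Elements of $K$ are given by their rational coordinates in the powers of $\theta$, in binary.

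**Lemma 6.1.** *The value $M(k)$ is available for every $k\in K^n$.*

*Proof.* Let $D=\binom n2$, and fix a positive integer $q$ with $q\alpha,q\gamma\in\mathbb Z[\theta]$. Only terms of degree $D$ in the $z_i$ contribute to (2). Hence $D!\,q^DM$ has coefficients in $\mathbb Z[\theta]$. Expanding (2) also shows that the absolute values of their coordinates sum to at most $2^{\operatorname{poly}(n)}$.

First let $k\in\mathbb Z^n$. For a prime $p$, choose
$$k_i'\equiv k_i\pmod p,\qquad (i-1)p\le k_i'<ip.$$
The $k_i'$ are increasing. One query therefore gives the coordinates of $D!\,q^DM(k)$ modulo $p$. These coordinates have polynomial bit length, so polynomially many primes of polynomial magnitude determine them by Chinese remaindering.

In general, write $k_i=f_i(\theta)/d$, where $d$ is a positive integer and the $f_i$ are integer polynomials of degree less than $[K:\mathbb Q]$. Then $M(uf_1(v),\dots,uf_n(v))$ is a polynomial of degree $O(D)$ in $u,v$. Interpolate it from integer points, and substitute $u=1/d$ and $v=\theta$. ∎

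By interpolation, we can also compute the result of substituting univariate polynomials for the $k_i$. The next lemma describes what happens when groups of positions move far apart.

**Lemma 6.2.** *Partition $z_1,\dots,z_n$ into classes $C_0,\dots,C_m$ of sizes $n_0,\dots,n_m$. The classes may be interleaved. Let $L_j$ denote $L$ applied to the variables of $C_j$, in their given order, and put $E=\binom n2-\sum_j\binom{n_j}2$. For every series $H$,*
$$L\Big(H\prod_{j=0}^m\prod_{z\in C_j}\lambda(z)^{jT}\Big)=\omega\,(L_0L_1\cdots L_mH)\,T^E+\text{lower powers of }T.$$
*The constant $\omega$ is nonzero, independent of $H$, and computable in polynomial time.*

*Proof.* The multiplier of $H$ is symmetric within each class. So the left side depends only on the antisymmetrization of $H$ within the classes.

Let $z^\delta$ be the monomial whose exponents in $C_j$ are $0,\dots,n_j-1$. The antisymmetrization of $H$ within the classes equals that of $(L_0\cdots L_mH)z^\delta$, up to terms of higher degree. We may therefore replace $H$ by this multiple of $z^\delta$ plus terms of higher degree.

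By (2), the part of the multiplier of degree $d$ in the variables has degree at most $d$ in $T$. Its $T^d$ term agrees with that of $\prod_j\prod_{z\in C_j}e^{j\gamma Tz}$. Since $L$ reads only total degree $\binom n2$, the claimed formula holds with
$$\omega=L\Big(z^\delta\prod_j\prod_{z\in C_j}e^{j\gamma z}\Big).$$

This is the determinant of the first $n$ Taylor coefficients of the functions $z^ae^{j\gamma z}$, where $0\le a<n_j$. Since $\gamma\ne0$, these functions form a basis of solutions of the differential equation $\prod_j(\frac d{dz}-j\gamma)^{n_j}f=0$. Their Wronskian at 0 is nonzero, and so $\omega\ne0$. ∎

We apply this lemma with one class wrapped around each variable that we wish to control. Put
$$r(z,w)=\frac{s(w,z)}{s(z,w)}=1+\frac{\kappa(z-w)}{g(z)+\alpha zw}=\sum_{j\ge0}r_j(z)w^j.$$
For $j\ge1$,
$$r_j(z)=-\kappa(-\alpha z)^{j-1}\,\frac{g(z)+\alpha z^2}{g(z)^{j+1}}.\tag{3}$$

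Fix $N\geq 1$. For vectors $v_i=(v_{i0},\dots,v_{iN})\in K^{N+1}$, define the multilinear form
$$\mathcal B(v_1,\dots,v_N)=\mathcal A(P_1,\dots,P_N),\qquad P_i=g^{(N+1)(N-i+1)}\sum_{j=0}^Nv_{ij}r_j.\tag{4}$$
For $t\in K^N$, define $\varphi(t)\in K^{N+1}$ by
$$\varphi_j(t)=\mathcal A(z^j,\lambda^{t_1},\dots,\lambda^{t_N}),\qquad 0\le j\le N.$$

**Lemma 6.3.** *The value $\mathcal B(\varphi(t^{(1)}),\dots,\varphi(t^{(N)}))$ is available for all $t^{(1)},\dots,t^{(N)}\in K^N$.*

*Proof.* Use $M$ with $N$ consecutive blocks of $N+2$ arguments. The variables of block $i$, and their exponents in (2), are as follows.

| variable | $w_i$ | $z_i$ | $y_{i1}$ | $\cdots$ | $y_{iN}$ |
|---|---|---|---|---|---|
| exponent of $\lambda$ | $iT$ | $0$ | $iT+t^{(i)}_1$ | $\cdots$ | $iT+t^{(i)}_N$ |

Let $C_0=\{z_1,\dots,z_N\}$ and $C_i=\{w_i,y_{i1},\dots,y_{iN}\}$. Let $H$ be the product of all the factors $s$ and all the factors $\lambda(y_{ia})^{t^{(i)}_a}$. By Lemmas 6.1 and 6.2, the value $L_0\cdots L_NH$ is available.

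For $i\ge1$, every variable outside $C_i\cup\{z_i\}$ comes before all of $C_i$ or after all of it. The product of its factors with $C_i$ is therefore symmetric in $C_i$. The factors between $z_i$ and $C_i$ multiply to
$$r(z_i,w_i)\prod_{u\in C_i}s(z_i,u).$$
Hence the factors between different classes multiply to $S\prod_ir(z_i,w_i)$, where $S$ is symmetric in each of $C_1,\dots,C_N$.

By (1), we may set the variables of these classes to zero in $S$. Since $s(z,0)=g(z)$ and $s(0,z)=1$, this replaces $S$ by $\prod_ig(z_i)^{(N+1)(N-i+1)}$.

Applying $L_i$ to the remaining factors that involve $C_i$ gives $\sum_{j=0}^N\varphi_j(t^{(i)})r_j(z_i)$. Applying $L_0$ then gives (4). ∎

We next pass from the vectors $\varphi(t)$ to all vectors. The method is to invert a polynomial map as a truncated power series. Bläser and Jindal [1] used this method for symmetric polynomials.

**Lemma 6.4.** *The value $\mathcal A(P_1,\dots,P_N)$ is available for all $P_1,\dots,P_N\in K[z]/(z^N)$.*

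*Proof.* Since $\alpha\kappa\ne0$, equation (3) shows that $r_j$ has order exactly $j-1$ for $j\geq 1$. Thus $r_1,\dots,r_N$ form a basis of $K[z]/(z^N)$. As $g$ is a unit, linear algebra puts any $P_1,\dots,P_N$ in the form (4). It suffices to evaluate $\mathcal B$ on arbitrary vectors.

Define $\psi:K^{N+1}\to K^{N+1}$ by $\psi(t_0,t)=t_0\varphi(t)$. By Lemma 6.3 and multilinearity, $\mathcal B$ is available on values of $\psi$ with given arguments. The map $\psi$ is itself available. Indeed, $\lambda-1$ has order one, so each $z^j$ is a computable linear combination of $1,\lambda,\dots,\lambda^N$ modulo $z^{N+1}$. Thus $\varphi_j(t)$ is a linear combination of values of $M$.

*A point where $\psi$ is nonsingular.* The polynomial $\varphi_j$ has degree at most $\binom{N+1}2-j$. Its homogeneous part of that degree is
$$\pm\det\Big(\frac{(\gamma t_a)^d}{d!}\Big)_{1\le a\le N,\ d\in\{0,\dots,N\}\setminus\{j\}}.$$
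This is a nonzero constant times $V(t)e_{N-j}(t)$. Here $V$ is the Vandermonde product and $e_i$ is the $i$th elementary symmetric polynomial.

The Jacobian determinant of $(e_1,\dots,e_N)$ is $\pm V$. Hence that of $t_0V\cdot(1,e_1,\dots,e_N)$ is $\pm t_0^NV^{N+2}$. It follows that the Jacobian determinant of $\psi$ at $(1,T,2T,\dots,NT)$ is a nonzero polynomial in $T$, of degree $(N+2)\binom N2$.

Derivatives of $\psi$ are available by interpolation. Trying polynomially many integers $T$, we find a point $p$ at which the Jacobian matrix $J$ is invertible. Put $v_*=\psi(p)$.

*Formal inversion.* For each target vector $v_i$, we find a polynomial curve $p_i(\varepsilon)$ of degree at most $N$ such that $p_i(0)=p$ and
$$\psi(p_i(\varepsilon))\equiv v_*+\varepsilon(v_i-v_*)\pmod{\varepsilon^{N+1}}.\tag{5}$$
Suppose the congruence holds modulo $\varepsilon^j$, where $j\geq 1$. Compute the coefficient $c$ of $\varepsilon^j$ in the left side minus the right side. Subtracting $\varepsilon^jJ^{-1}c$ from the curve makes the congruence hold modulo $\varepsilon^{j+1}$.

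The resulting coefficients have polynomial bit length. To see this, put $u=p_i-p$ and rewrite (5) as
$$u\equiv\varepsilon J^{-1}(v_i-v_*)+Q(u),$$
where the polynomial map $Q$ has no terms of degree below two. As in Lemma 6.1, the coefficients on the right have a common denominator of polynomial bit length. After clearing it, the absolute values of their coordinates have a sum of polynomial bit length.

The coefficient of $\varepsilon^j$ in $u$ expands over rooted ordered trees with $j$ leaves and at least two children at each internal node. Each such tree has fewer than $2j$ nodes, and there are at most $16^j$ trees. Each node contributes one coefficient from the right side, summed over its possible indices. This gives the required bound.

*Evaluation.* Interpolate the polynomial
$$\mathcal B\big(\psi(p_1(\varepsilon)),\dots,\psi(p_N(\varepsilon))\big),$$
whose degree is polynomial in $N$. By (5), it agrees modulo $\varepsilon^{N+1}$ with
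$$\mathcal B\big(v_*+\varepsilon(v_1-v_*),\dots,v_*+\varepsilon(v_N-v_*)\big).$$
The latter polynomial has degree at most $N$, so we know it exactly. Set $\varepsilon=1$. ∎

The last step uses two consecutive arguments of $\mathcal A$ to produce an indecomposable exterior 2-form. That products of such forms can encode permanents is known from work of Gurvits [9] and Ivanov [10].

**Lemma 6.5.** *The number of perfect matchings of a bipartite graph is available.*

*Proof.* Let $G$ have $n$ vertices on each side, no isolated vertices, and edges numbered $0,\dots,m-1$. Put $N=4m$. The first $2m$ arguments of $\mathcal A$ are the consecutive pairs
$$z^{4e}\,\frac{1+z^3}{g(z)},\qquad z^{4e}\qquad(0\le e<m).$$

Let $X$ be the $n\times m$ incidence matrix of the left vertices. Define an $(m-n)\times m$ matrix $Y$ as follows. For a right vertex with edges $e_1,\dots,e_d$, include $d-1$ rows. The $j$th of these has ones in columns $e_j,e_{j+1}$ and zeros elsewhere.

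For a set $S$ of $n$ edges, consider the submatrices on the columns $S$ and on their complement $\bar S$.

- $\det(X_S)^2$ is 1 if $S$ has one edge at each left vertex, and is 0 otherwise.
- $\det(Y_{\bar S})^2$ is 1 if $S$ has one edge at each right vertex, and is 0 otherwise.

The remaining $2m$ arguments of $\mathcal A$ are $p(\tau z)$, where $p$ runs through the four families
$$\sum_eX_{ie}z^{4e},\qquad \sum_eX_{ie}z^{4e+3},\qquad \sum_eY_{ie}z^{4e+1},\qquad \sum_eY_{ie}z^{4e+2},$$
and $i$ runs through the rows of the relevant matrix. By Lemma 6.4 and interpolation, the resulting polynomial in $\tau$ is available.

Let $z,w$ be the two variables of the pair for edge $e$. Together with their factor $s(z,w)$, they contribute
$$(zw)^{4e}(1+z^3)\Big(1+\frac{\alpha zw}{1-\kappa z}\Big)=(zw)^{4e}\big(1+\alpha zw+z^3+\alpha\kappa z^2w+\cdots\big),$$
where the omitted terms in the last parentheses have degree at least four. The product of all other factors is symmetric in $z,w$, because these variables are consecutive. So the symmetric terms $1+\alpha zw$ cancel under $L$.

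Each pair now has degree at least $8e+3$, and
$$d_0:=\sum_{e=0}^{m-1}(8e+3)=\tfrac12\binom N2.$$
The coefficient of $\tau^{d_0}$ therefore uses only the lowest part of each pair and the constant terms of all remaining factors $s$.

Write $u_j$ for $z^j$ as an exterior generator. The coefficient of $\tau^{d_0}$ is then the coefficient of $u_0\wedge\dots\wedge u_{N-1}$ in
$$\bigwedge_{e=0}^{m-1}\big(u_{4e+3}\wedge u_{4e}+\alpha\kappa\,u_{4e+2}\wedge u_{4e+1}\big)\ \wedge\ \bigwedge_p p.$$

Let $S$ be the set of edges for which the second summand is chosen. The two families built from $X$ must supply $u_{4e}$ and $u_{4e+3}$ for $e\in S$. This forces $|S|=n$ and contributes $\det(X_S)^2$. The two families built from $Y$ must supply $u_{4e+1}$ and $u_{4e+2}$ for $e\notin S$, and contribute $\det(Y_{\bar S})^2$.

Regrouping the supplied generators into pairs by edge gives a sign that depends only on $m$ and $n$. These pairs commute. Moreover, either choice for an edge gives $-u_{4e}\wedge u_{4e+1}\wedge u_{4e+2}\wedge u_{4e+3}$. Hence the overall sign is independent of $S$, and the coefficient is
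$$\pm(\alpha\kappa)^n\sum_{|S|=n}\det(X_S)^2\det(Y_{\bar S})^2.$$
The sum is the number of perfect matchings of $G$, and $\alpha\kappa\ne0$. ∎

*Proof of Theorem 3.1.* Lemmas 2.2, 4.1 and 5.1 give the algorithms. For all other weights, Lemma 6.5 and Theorem 2.1 give #P-hardness for three-sided domain walls.

Every rectangle queried has $n$ columns and $h\ge n$ rows. Add $h-n$ columns on the right, with all their boundary edges empty. No path can enter these columns, since it could not leave them. The resulting square has partition function $a_1^{h(h-n)}Z$, and $a_1\ne0$. Hence the problem is also #P-hard on squares. ∎

## References

1. M. Bläser and G. Jindal. On the complexity of symmetric polynomials. ITCS 2019.
2. A. Borodin. On a family of symmetric rational functions. *Adv. Math.* 306 (2017).
3. J.-Y. Cai, Z. Fu and S. Shao. New planar P-time computable six-vertex models and a complete complexity classification. SODA 2021. arXiv:1704.01657.
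4. J.-Y. Cai, Z. Fu and M. Xia. Complexity classification of the six-vertex model. *Inform. and Comput.* 259 (2018). arXiv:1702.02863.
5. A. Fan, J.-Y. Cai, S. Shao and Z. Tang. New planar algorithms and a full complexity classification of the eight-vertex model. arXiv:2602.11292.
6. B. Feigin and A. Odesskii. A family of elliptic algebras. *Int. Math. Res. Notices* (1997).
7. I. Fischer. The number of monotone triangles with prescribed bottom row. *Adv. in Appl. Math.* 37 (2006).
8. J. Guan, S. Shao and K. Shi. An LP algorithm for counting Eulerian orientations through the lens of quasi-polymorphism. arXiv:2607.27961.
9. L. Gurvits. On the complexity of mixed discriminants and related problems. MFCS 2005.
10. D. A. Ivanov. Computational complexity of exterior products and multiparticle amplitudes of noninteracting fermions in entangled states. *Phys. Rev. A* 96 (2017).
11. A. G. Izergin, D. A. Coker and V. E. Korepin. Determinant formula for the six-vertex model. *J. Phys. A* 25 (1992).
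12. G. Kuperberg. Another proof of the alternating-sign matrix conjecture. *Int. Math. Res. Notices* (1996).
13. E. H. Lieb. Residual entropy of square ice. *Phys. Rev.* 162 (1967).
14. C. Liu, B. Meng and J. Wang. A full complexity dichotomy for complex-valued Boolean Holant problems. arXiv:2610.00081.
15. B. Meng, J. Wang and M. Xia. The $\mathrm{FP}^{\mathrm{NP}}$ versus #P dichotomy for #EO. arXiv:2502.02012.
16. K. Motegi and K. Sakai. Vertex models, TASEP and Grothendieck polynomials. *J. Phys. A* 46 (2013).
17. L. G. Valiant. The complexity of computing the permanent. *Theoret. Comput. Sci.* 8 (1979).
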